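\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mb}{\overline{M}_{g,n}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alb}{Alb}
\numberwithin{equation}{section}

\begin{document}

\title[On a question of Kisin]{On a question of Kisin on finite mapping class group orbits for surfaces with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a compact surface of genus at least $3$ with a base point on its boundary. We show that a linear representation of $\pi_1(S)$ with finite orbit under the mapping class group has finite image, whatever its rank. This answers Kisin's question for the representation varieties of these surfaces and gives new cases of the Putman--Wieland conjecture. The proof rests on a finiteness criterion: in genus at least $3$, a linear representation of a mapping class group has finite image if its restrictions to a one-holed torus and to a non-separating four-holed sphere do.
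\end{abstract}

\maketitle

\section{Introduction}

A representation of a surface group with finite image has finite orbit under the mapping class group. A question attributed to Kisin, which originates in the $p$-curvature conjecture, asks whether the converse holds (see \cite{KS}, \cite{BKMS}). It has two forms, according to whether or not conjugate representations are identified.

For conjugacy classes the answer is negative, as Koberda and Santharoubane showed using quantum representations \cite{KS}. It becomes positive when the rank is small compared with the genus. Representations into $\mathrm{SL}_2(\C)$ were treated in \cite{BGMW}, and the general result is the following.

\begin{theorem}[Landesman--Litt \cite{LL}]\label{LL}
Consider a complex representation of rank less than $\sqrt{g+1}$ of the fundamental group of a possibly punctured surface of genus $g$. If its conjugacy class has finite orbit under the mapping class group, then its image is finite.
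\end{theorem}

For actual homomorphisms one needs a base point. When the surface is closed, the answer is positive with no condition on the rank.

\begin{theorem}[Biswas--Koberda--Mj--Santharoubane \cite{BKMS}]\label{BKMS}
Let $\Sigma$ be a closed surface of genus at least $2$ with a marked point $*$. A homomorphism from $\pi_1(\Sigma,*)$ to a group has finite image if its orbit under the mapping class group of $(\Sigma,*)$ is finite.
\end{theorem}

In this situation the mapping class group contains every inner automorphism of $\pi_1(\Sigma,*)$, so the center of the image has finite index. The same is true for the full automorphism group of a free group, which is also treated in \cite{BKMS}.

Now let $S$ be a compact surface with boundary and let $*\in\partial S$. The mapping class group $\Mod(S)$ fixes $\partial S$ pointwise and acts on $\Hom(\pi_1(S,*),\GL_r(\C))$. It induces no inner automorphisms other than conjugation by powers of the boundary loop, so the argument for Theorem \ref{BKMS} is not available. In fact its conclusion is false in genus $0$ and $1$ (Example \ref{low}). To our knowledge, for representations of arbitrary rank the question has remained open in all higher genera. We answer it in genus at least $3$.

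\begin{theorem}\label{main}
Let $S$ be a compact connected oriented surface of genus $g\geq 3$ with non-empty boundary, and let $*\in \partial S$. A homomorphism $\rho:\pi_1(S,*)\to \GL_r(\C)$ has finite orbit under $\Mod(S)$ if and only if it has finite image.
\end{theorem}

There is no restriction on $r$, and $\rho$ need not be semisimple. Our method does not decide the case of genus $2$.

The non-semisimple case bears on a conjecture of Putman and Wieland \cite{PW}. In terms of local systems, it predicts that if $\sigma$ is a representation of $\pi_1(S,*)$ with finite image, then no non-zero class in the parabolic part of $H^1(S,\sigma)$ has finite orbit under the stabilizer of $\sigma$ in $\Mod(S)$. This is false in genus $2$ \cite{Mar}. It is known for abelian covers of closed surfaces of genus at least $3$ \cite{Loo}, and for irreducible $\sigma$ of rank less than $g$ \cite{LL}. We obtain it in every rank under a condition at one boundary component.

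\begin{corollary}\label{PW}
Let $S$ be as in Theorem \ref{main} and let $\sigma$ be a complex representation of $\pi_1(S,*)$ with finite image. Suppose that $1$ is not an eigenvalue of the monodromy along the boundary component containing $*$. Then no non-zero class in $H^1(S,\sigma)$ has finite orbit under the stabilizer of $\sigma$.
\end{corollary}

We deduce Theorem \ref{main} from a statement about mapping class groups. Let $\Mod_{g,n}$ be the pure mapping class group of a closed surface of genus $g\geq 3$ with $n\geq 0$ marked points. In this surface, choose a one-holed torus $H$ and a four-holed sphere $P$ with connected complement, neither of which contains a marked point.

\begin{theorem}\label{criterion}
If a representation $\tau:\Mod_{g,n}\to \GL_r(\C)$ has finite image on $\Mod(H)$ and on $\Mod(P)$, then $\tau$ has finite image.
\end{theorem}

It would not be enough to assume that all Dehn twists have images of finite order, as the quantum representations show \cite{Fun}.

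Let us describe the proof. The subsurfaces $H$ and $P$ correspond to two curves $Z_1$ and $Z_2$ in the boundary of $\Mb$. We show that a morphism from $\Mb$ to a projective variety which contracts both of them is constant. Intersection numbers do not suffice for this, since the classes $\psi_i$ are big and nef and have degree zero on $Z_1$ and $Z_2$. We combine test curves from \cite{GKM} with Keel's observation that these classes fail to be semiample in characteristic zero \cite{Keel}. We then show that a representation with infinite image would produce such a morphism on a cover of $\Mb$. Here we follow the strategy used for the linear Shafarevich conjecture \cite{Eys}, \cite{EKPR}, \cite{BBT}, which treats $p$-adically unbounded representations, variations of Hodge structure and unipotent representations in turn. Finiteness theorems of a similar kind, under a positivity hypothesis on the curves, go back to \cite{LR}.

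Section \ref{prelim} fixes notation and states the results we need from Hodge theory. Section \ref{contr} studies contractions of $\Mb$ and of its covers. Theorem \ref{criterion} is proved in Section \ref{proofcrit}, and Theorem \ref{main} and Corollary \ref{PW} in Section \ref{proofmain}. Section \ref{further} gives an application to conjugacy classes and discusses low genus.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
Varieties are irreducible and defined over $\C$. Unless stated otherwise, $g\geq 3$. We write $\Mb$ for the coarse moduli space of stable $n$-pointed curves of genus $g$, and compute intersection numbers on the moduli stack. The rational Picard group has a basis consisting of the Hodge class $\lambda$, the cotangent classes $\psi_1,\dots,\psi_n$, and the boundary classes $\delta_{\mathrm{irr}}$ and $\delta_{h,I}=\delta_{g-h,I^c}$ \cite{AC}. Here $\delta_{h,I}$ is the class of the locus of curves with a node that cuts off a subcurve of genus $h$ carrying the marked points indexed by $I$.

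We fix two curves in $\Mb$.
\begin{itemize}
\item The curve $Z_1$ is obtained by attaching a varying stable $1$-pointed curve of genus $1$ to a fixed smooth curve of genus $g-1$.
\item The curve $Z_2$ is obtained by attaching a varying stable $4$-pointed curve of genus $0$, at its four points, to a fixed smooth connected curve of genus $g-3$.
\end{itemize}
In both cases the $n$ marked points lie on the fixed component.

\subsection{Local systems on quasi-projective varieties}
In this subsection $X$ is a smooth projective variety, $D\subset X$ is a simple normal crossing divisor, and $W=X\setminus D$. A representation of $\pi_1(W)$ is \emph{unipotent at infinity} if small loops around the components of $D$ have unipotent images.

The first result comes from the theory of pluriharmonic maps to buildings. This theory is due to Gromov and Schoen in the compact case \cite{GS}. For the quasi-projective case see \cite{JZ}, \cite{BDDM}, \cite{CDY} and \cite{DM}.

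\begin{theorem}\label{building}
Let $F$ be a finite extension of $\Q_p$, and let $\varrho:\pi_1(W)\to \GL_r(F)$ be semisimple and unipotent at infinity. There are a smooth projective variety $Y$, a generically finite surjective morphism $\nu:Y\to X$, and holomorphic $1$-forms $\eta_1,\dots,\eta_m$ on $Y$ which are also sections of $\nu^*\Omega^1_X(\log D)$, with the following properties.
\begin{enumerate}
\item If all the $\eta_i$ are zero, then $\varrho$ has bounded image.
\item Let $f:C\to \nu^{-1}(W)$ be a morphism from a smooth projective curve. If $(\nu\circ f)^*\varrho$ has bounded image, then $f^*\eta_i=0$ for all $i$.
\end{enumerate}
\end{theorem}

The variety $Y$ is a resolution of the spectral cover. For a general semisimple representation the $\eta_i$ are logarithmic forms, whose residues are governed by the translation lengths of the local monodromies. These lengths vanish under our hypothesis, which is why the $\eta_i$ are holomorphic.

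\begin{theorem}[Simpson \cite{Sim}, Mochizuki \cite{Mo1}, \cite{Mo2}]\label{circle}
Let $\varrho:\pi_1(W)\to\GL_r(\C)$ be semisimple and unipotent at infinity. Its pullback along any morphism from a smooth projective curve to $W$ is semisimple. Multiplying the Higgs field by $t\in U(1)$ gives a continuous family $\varrho_t$ of conjugacy classes of semisimple representations which are unipotent at infinity, with $\varrho_1=\varrho$. This construction commutes with such pullbacks. If $\varrho_t\cong\varrho$ for all $t$, then $\varrho$ underlies a polarizable complex variation of Hodge structure.
\end{theorem}

\begin{theorem}[Simpson]\label{integral}
Let $\varrho$ be an irreducible complex representation of $\pi_1(W)$ whose traces are algebraic integers. Suppose that all Galois conjugates of $\varrho$ underlie polarizable complex variations of Hodge structure. Then there is a polarizable integral variation of Hodge structure whose complex monodromy representation is a direct sum of Galois conjugates of $\varrho$ and contains $\varrho$.
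\end{theorem}

This is the content of the proof of \cite[Theorem 5]{Sim}, in which rigidity serves to guarantee that the traces are algebraic and that the conjugates are variations of Hodge structure. Integrality of the traces then provides an invariant lattice.

Finally, consider a polarizable integral variation of Hodge structure on $W$ which is unipotent at infinity. Its Hodge bundles extend canonically to vector bundles $F^p$ on $X$, and its \emph{Griffiths bundle} is $N=\bigotimes_p\det F^p$. The formation of $N$ commutes with pullback under maps of normal crossing pairs. By the curvature computations of Griffiths, the degree of $N$ on a curve meeting $W$ is zero exactly when the period map is constant on that curve.

\begin{theorem}[Bakker--Filipazzi--Mauri--Tsimerman \cite{BFMT}]\label{semiample}
The Griffiths bundle $N$ is semiample.
\end{theorem}

\section{Contractions of the moduli space of curves}\label{contr}

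\subsection{Semiample classes}
We recall Keel's example \cite{Keel}, with a proof.

\begin{lemma}[Keel]\label{keel}
Let $C$ be a smooth projective curve of genus $2$, let $\Delta\subset C\times C$ be the diagonal, and let $c\in\Q$. If $c\,(\mathrm{pr}_1^*K_C+\Delta)$ is semiample, then $c=0$.
\end{lemma}

\begin{proof}
The class has degree zero on $\Delta$. If it is semiample, a multiple of it is therefore trivial on a neighborhood of $\Delta$. Its first Chern class then has zero image in
$$H^1(\Delta,\Omega^1_{C\times C}|_\Delta)=H^1(C,K_C)\oplus H^1(C,K_C)=\C^2.$$
The image of the class of $\mathrm{pr}_1^*K_C$ is $(2,0)$. The two coordinates of the image of the class of $\Delta$ are equal by symmetry, and their sum is $\Delta^2=-2$. Hence $c\,(1,-1)=0$.
\end{proof}

\begin{proposition}\label{pic}
Let $L\in \mathrm{Pic}(\Mb)\otimes\Q$ be semiample. If $L\cdot Z_1=L\cdot Z_2=0$, then $L=0$.
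\end{proposition}

\begin{proof}
Write
$$L=a\lambda+\sum_i c_i\psi_i-b_{\mathrm{irr}}\delta_{\mathrm{irr}}-\sum b_{h,I}\delta_{h,I},$$
where each boundary class occurs once. We evaluate $L$ on families over $\overline M_{0,4}$ in which fixed smooth curves, carrying all the marked points, are attached to the four points of a varying rational curve. On such a family $\lambda$ and the $\psi_i$ have degree zero. Each of the four points contributes $-1$ to the boundary class of the node which it forms. Each of the three degenerate members contributes $+1$ to the boundary class of its new node.

For $Z_2$ all of these nodes are non-separating. Thus $\delta_{\mathrm{irr}}$ has degree $-1$, the other classes have degree zero, and $b_{\mathrm{irr}}=0$.

Since $g\geq 3$, every separating boundary class can be written as $\delta_{h,I}$ with $g-h\geq 2$. Attach a curve of genus $h$ with the marked points $I$ to the first point. Attach a connected curve of genus $g-h-2$ with the marked points $I^c$ to the other three. The only separating node is the one at the first point, so $L$ has degree $b_{h,I}$. As $L$ is nef,
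\begin{equation}\label{pos}
b_{h,I}\geq 0\qquad\text{for all }h,I.
\end{equation}

Next suppose that $1\leq h\leq g-1$. Attach a connected curve of genus $h-1$ with the marked points $I$ to the first two points, and a connected curve of genus $g-h-1$ with the marked points $I^c$ to the last two. If one of these curves would be rational without marked points, glue the two points to each other instead. Exactly one member of this family has a separating node, and this node has type $(h,I)$. So $L$ has degree $-b_{h,I}$, and by \eqref{pos},
\begin{equation}\label{zero}
b_{h,I}=0\qquad\text{for }1\leq h\leq g-1.
\end{equation}

On $Z_1$ the class $\lambda$ has positive degree, while the $\psi_i$ and the $\delta_{0,I}$ have degree zero. Hence $a=0$, and
$$L=\sum_i c_i\psi_i-\sum_I b_{0,I}\delta_{0,I}.$$

Fix $i$ and a smooth curve $C$ of genus $2$. The surface $C\times C$ parametrizes stable $2$-pointed curves $(C,x,y)$, with a rational tail when $x=y$. Take $x$ as the $i$-th marked point, and attach at $y$ a fixed smooth curve of genus $g-2\geq 1$ carrying the other marked points. This defines a morphism $C\times C\to \Mb$ whose image is disjoint from the divisors $\delta_{0,I}$. The class $\psi_i$ pulls back to $\mathrm{pr}_1^*K_C+\Delta$, and the other $\psi_j$ pull back to zero. Lemma \ref{keel} gives $c_i=0$.

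By \eqref{pos}, the class $-L$ is now effective. Since $L$ is nef, it is zero.
\end{proof}

\begin{corollary}\label{const}
Let $Y$ be a normal projective variety and $q:Y\to\Mb$ a generically finite surjective morphism. Suppose that a morphism $\varphi:Y\to\mathbb P^N$ contracts every curve whose image under $q$ is a point, $Z_1$ or $Z_2$. Then $\varphi$ is constant.
\end{corollary}

\begin{proof}
The morphism $\varphi$ factors through the Stein factorization of $q$, so we may assume that $q$ is finite. Let $L$ be the norm of $\varphi^*\mathcal O(1)$, a line bundle on the normal variety $\Mb$. The norm of a linear form $\ell$ is a section of $L$ which vanishes at $z$ exactly when $\ell$ has a zero on the finite set $\varphi(q^{-1}(z))$. Hence $L$ is globally generated. The set $\varphi(q^{-1}(Z_1\cup Z_2))$ is also finite, so $L$ has degree zero on $Z_1$ and $Z_2$. By Proposition \ref{pic}, $L$ is torsion, and its non-zero sections vanish nowhere. A general hyperplane is therefore disjoint from $\varphi(Y)$.
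\end{proof}

\subsection{One-forms on covers}\label{covers}
Let $\Gamma\subset\Mod_{g,n}$ be a torsion-free normal subgroup of finite index. The quotient $U$ of Teichm\"uller space by $\Gamma$ is a smooth quasi-projective variety, \'etale over the moduli stack, with $\pi_1(U)=\Gamma$. Let $X_\Gamma$ be the normalization of $\Mb$ in $U$. Choose a projective resolution $X\to X_\Gamma$ which is an isomorphism over $U$ and for which $D=X\setminus U$ is a simple normal crossing divisor. Write $p:X\to\Mb$ for the natural map.

For $z\in\Mb$, let $B_z$ be a small ball in the versal deformation space of the corresponding stable curve, invariant under its automorphisms. It has coordinates $t_1,\dots,t_d$ in which the singular curves form the divisor $t_1\cdots t_k=0$, and it is finite over a neighborhood of $z$.

\begin{proposition}\label{forms}
Let $Y$ be a smooth projective variety and $\nu:Y\to X$ a generically finite surjective morphism. Let $\eta$ be a holomorphic $1$-form on $Y$ which is also a section of $\nu^*\Omega^1_X(\log D)$. If $\eta$ restricts to zero on every curve in $Y$ which maps onto $Z_1$ or $Z_2$, then $\eta=0$.
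\end{proposition}

\begin{proof}
Let $q=p\circ\nu$, with Stein factorization $Y\to Y_0\to\Mb$. We first show that $\eta$ restricts to zero on every curve in a fiber $q^{-1}(z)$. Let $B'$ be the normalization of $B_z\times_{\Mb}Y_0$, which is finite over $B_z$. On $B'$ we can write
$$\eta=\sum_{i\leq k}h_i\frac{dt_i}{t_i}+\sum_{i>k}h_i\,dt_i$$
with meromorphic functions $h_i$.

The maps $Y\to Y_0$ and $X\to X_\Gamma$ are isomorphisms outside subsets of codimension at least $2$ in their targets. A general point of any divisor in $B'$ maps to the complements of these subsets. Since $U$ is \'etale over the moduli stack, the forms $dt_i/t_i$ for $i\leq k$ and $dt_i$ for $i>k$ give a basis of the pullback of $\Omega^1_X(\log D)$ at such a point. Therefore the $h_i$ are holomorphic in codimension one, and so everywhere. Moreover $\eta$ has no pole at such a point, so for $i\leq k$ the function $h_i$ vanishes on the preimage of $\{t_i=0\}$.

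Choose a resolution $B''\to B'$ which maps to $Y$ and in which the fiber over $0\in B_z$ is a divisor. Let $E$ be a component of this fiber, with local equation $e$ at a general point. For $i\leq k$, the function $h_i$ is divisible by $e$, and $dt_i/t_i$ is the sum of a constant multiple of $de/e$ and a holomorphic form. So $h_i\,dt_i/t_i$ restricts to zero on $E$. The other terms also restrict to zero, since the $t_i$ vanish on $E$. The divisors $E$ cover $q^{-1}(z)$, which proves our claim.

Let $A'\subset\Alb(Y)$ be the abelian subvariety generated by the images of the Jacobians of the normalizations of all curves on which $\eta$ restricts to zero. Then $\eta$ is pulled back from $\Alb(Y)/A'$. The morphism $Y\to\Alb(Y)/A'$ satisfies the hypothesis of Corollary \ref{const}. It is thus constant, and $\eta=0$.
\end{proof}

\section{The finiteness criterion}\label{proofcrit}

In this section we prove Theorem \ref{criterion}.

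\subsection{Setup}
Let $\tau$ be as in the statement. Recall that a subgroup of $\GL_r(\C)$ is \emph{neat} if the eigenvalues of each of its elements generate a torsion-free subgroup of $\C^*$. A finitely generated linear group has a neat subgroup of finite index \cite[Theorem 6.11]{Rag}. We may therefore choose $\Gamma$ in Section \ref{covers} so that $\tau(\Gamma)$ is neat, and in particular torsion-free.

Let $D_1\subset D$ be the union of the components around which $\tau|_\Gamma$ has non-trivial monodromy, and put $W=X\setminus D_1$. Then $\tau|_\Gamma$ factors through a representation $\tau_W$ of $\pi_1(W)$. We say that a morphism $f:C\to X$ from a smooth projective curve is \emph{special} if $p(f(C))\subset Z_1\cup Z_2$.

\begin{lemma}\label{monodromy}
The representation $\tau_W$ is unipotent at infinity. Every special curve maps into $W$, and the pullback of $\tau_W$ to it is trivial.
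\end{lemma}

\begin{proof}
It is well known that the eigenvalues of the image of a Dehn twist $T_c$ are roots of unity (see \cite{Bri}, \cite{AS}). Indeed, since $g\geq3$, cutting along $c$ leaves a component $S'$ of genus at least $2$. The group $\Mod(S')$ has finite abelianization \cite{Kor}, and $T_c$ is the image of a central element of it. The claim follows by taking determinants on the generalized eigenspaces of $\tau(T_c)$.

The local orbifold fundamental group of the moduli of smooth curves at $z\in\Mb$ contains, with finite index, the abelian group generated by the twists about the vanishing cycles. A small loop around a component of $D$ which meets $p^{-1}(z)$ lies in a conjugate of this local group. The eigenvalues of its image are thus roots of unity, and they are equal to $1$ by neatness.

Suppose that $z\in Z_1\cup Z_2$. Up to conjugation, the twists about the vanishing cycles then all lie in $\Mod(H)$ or all lie in $\Mod(P)$. The local group therefore has finite image, and its intersection with $\Gamma$ has trivial image. Hence $p^{-1}(z)\subset W$, and the local system of $\tau_W$ is trivial near $p^{-1}(z)$.

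It remains to consider a special curve $C$ which maps onto $Z_1$ or $Z_2$, say $Z_2$. Let $C^\circ\subset C$ be a dense Zariski open subset over which the rational component is smooth. Push a loop in $C^\circ$ slightly into $U$. Up to a fixed conjugation, the resulting mapping class preserves $P$, and it acts on the complement of $P$, with its boundary components collapsed, as an automorphism of the fixed component. The mapping classes with this property form a group containing the image of $\Mod(P)$ with finite index. So the image of $\pi_1(C)$ is a finite subgroup of $\tau(\Gamma)$, and is trivial. The argument for $Z_1$ and $H$ is the same.
\end{proof}

Call a semisimple representation of $\pi_1(W)$ over a field of characteristic zero \emph{admissible} if it is unipotent at infinity and its pullback to every special curve has unipotent image. These are conditions on characteristic polynomials. The admissible representations of rank $s$ thus form a closed subset $R_s$, defined over $\Q$, of the character variety of $\pi_1(W)$. Direct summands and Galois conjugates of admissible representations are admissible. By Lemma \ref{monodromy}, so is the semisimplification of $\tau_W$.

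We show in Step (I) that the sets $R_s$ are finite, and in Step (II) that admissible representations have finite image. Step (III) deals with the unipotent part of $\tau_W$.

\subsection{Step (I): Rigidity and integrality}

\begin{lemma}\label{finite}
Each $R_s$ is finite, and the traces of an admissible complex representation are algebraic integers.
\end{lemma}

\begin{proof}
Let $\varrho$ be an admissible representation over a finite extension $F$ of $\Q_\ell$, for some prime $\ell$. A finitely generated unipotent subgroup of $\GL_s(F)$ is bounded, so the pullback of $\varrho$ to any special curve is bounded. Apply Theorem \ref{building} to $(X,D_1)$. The resulting forms $\eta_i$ satisfy the hypotheses of Proposition \ref{forms}, so they are zero. Hence $\varrho$ is bounded, and its traces lie in the ring of integers of $F$.

A point of $R_s(\overline\Q)$ comes from a representation over a number field. Applying the above at every finite place, we see that its traces are algebraic integers. The coordinate ring of $R_s$ is generated by trace functions. If $R_s$ had a component of positive dimension, some trace function would be non-constant on it, and would take all but finitely many values in $\overline\Q$ on its $\overline\Q$-points. This is impossible. So $R_s$ is finite and all its complex points are defined over $\overline\Q$.
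\end{proof}

\subsection{Step (II): Period maps}

\begin{lemma}\label{period}
An admissible complex representation has finite image.
\end{lemma}

\begin{proof}
Let $\varrho$ be admissible of rank $s$. We may assume that it is irreducible. By Theorem \ref{circle}, its pullback to a special curve is semisimple. It is also unipotent, so it is trivial. The pullbacks of the $\varrho_t$ to this curve are then trivial too. Thus $\varrho_t\in R_s$ for all $t\in U(1)$. Since $R_s$ is finite, this family is constant, and $\varrho$ underlies a polarizable complex variation of Hodge structure. The same holds for its Galois conjugates.

By Lemma \ref{finite} and Theorem \ref{integral}, $\varrho$ is a direct summand of the complex monodromy of a polarizable integral variation $\mathbb V$ on $W$, which is unipotent at infinity and has trivial monodromy on all special curves. The Griffiths bundle $N$ of $\mathbb V$ is semiample by Theorem \ref{semiample}. A variation with trivial monodromy on a projective curve is constant, so $N$ has degree zero on special curves.

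We claim that $N$ also has degree zero on every curve contracted by $p$. Such a curve lies over a point $z'\in X_\Gamma$, with image $z\in\Mb$. Let $\widetilde B\to B_z$ be the cover obtained by extracting $m$-th roots of $t_1,\dots,t_k$. For sufficiently divisible $m$ it lifts to a finite map from $\widetilde B$ onto a neighborhood of $z'$. The pullback of $\mathbb V$ has unipotent local monodromies, and its Griffiths bundle on $\widetilde B$ is trivial near the origin. Choose a smooth modification of $\widetilde B$ which maps to $X$ and has normal crossing boundary. On it, the pullbacks of the two Griffiths bundles agree. Its fiber over the origin surjects onto the fiber of $X$ over $z'$, and the claim follows.

By Corollary \ref{const}, the morphism defined by a power of $N$ is constant. So the period map of $\mathbb V$ is constant. The monodromy group of $\mathbb V$ then preserves both a lattice and the Hodge metric, and is finite.
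\end{proof}

\subsection{Step (III): The unipotent part}

\begin{proof}[Proof of Theorem \ref{criterion}]
By Lemma \ref{period}, the semisimplification of $\tau_W$ has finite image. Since $\tau(\Gamma)$ is neat, all its elements are therefore unipotent. Suppose that it is non-trivial. As a finitely generated torsion-free nilpotent group, it then surjects onto $\Z$. This gives a non-zero class $u\in H^1(W,\Z)$, whose pullback to every special curve is zero by Lemma \ref{monodromy}.

In genus at least $3$, a power of a Dehn twist which lies in $\Gamma$ has zero class in $H_1(\Gamma,\Q)$ (see \cite{Put}, \cite{Bri}). A power of a small loop around a component of $D_1$ is a product of such elements. Hence $u$ vanishes on these loops and extends to $X$. Write $u=[\eta+\overline\eta]$, where $\eta$ is a non-zero holomorphic $1$-form on $X$. By the Hodge decomposition, $\eta$ pulls back to zero on every special curve. This contradicts Proposition \ref{forms}, applied with $Y=X$. So $\tau(\Gamma)$ is trivial, and $\tau$ has finite image.
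\end{proof}

\section{Finite orbits and a proof of the main results}\label{proofmain}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\pi=\pi_1(S,*)$. Mapping classes do not change the image of $\rho$, and there are finitely many homomorphisms from $\pi$ to a given finite group. So a representation with finite image has finite orbit.

Conversely, suppose that the orbit $O$ of $\rho$ is finite. Let $\Lambda$ be the image of $\pi$ under $\bigoplus_{\rho'\in O}\rho'$. It suffices to show that $\Lambda$ is finite. The kernel of $\pi\to\Lambda$ is invariant under $\Mod(S)$, and $\Mod(S)$ acts on $\Lambda$ through its image $Q$ in the permutation group of $O$.

Choose an interior point $x$ near $*$, inside a collar of the boundary. Mapping classes supported outside this collar split the Birman exact sequence \cite[Chapter 4]{FM}, so that $\Mod(S,x)=\pi\rtimes\Mod(S)$. We obtain a surjection
$$\Mod(S,x)\longrightarrow\Lambda\rtimes Q.$$
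The group $\Lambda\rtimes Q$ is linear, since it contains $\Lambda$ with finite index. Let $G$ be its Zariski closure in a faithful representation, and $Z(G)$ the center of $G$.

Let $b$ be the number of boundary components of $S$. Capping each of them with a once-marked disc identifies $\Mod_{g,b+1}$ with the quotient of $\Mod(S,x)$ by the boundary twists. As these are central, we get a homomorphism
$$\tau:\Mod_{g,b+1}\longrightarrow G/Z(G)$$
to a linear algebraic group. We can choose $H$ and $P$ inside $S$ and outside the collar. Then $\Mod(H)$ and $\Mod(P)$ map to the finite group $Q$. By Theorem \ref{criterion}, $\tau$ has finite image. Hence the center of $\Lambda$ has finite index, and $[\Lambda,\Lambda]$ is finite by Schur's theorem.

As $\Lambda$ is finitely generated, it remains to see that every homomorphism $\Lambda\to\Z$ is zero. Such a homomorphism gives a class $u\in H^1(S,\Z)$ with finite orbit. The $k$-th power of the twist about a simple closed curve $c$ sends $u$ to $u\pm k\,u(c)\langle\,\cdot\,,c\rangle$. If $c$ is non-separating then $\langle\,\cdot\,,c\rangle\neq0$, so $u(c)=0$. Non-separating curves generate $H_1(S,\Z)$, and so $u=0$.
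\end{proof}

\begin{proof}[Proof of Corollary \ref{PW}]
Let $c\in\pi_1(S,*)$ be the boundary loop through $*$. It is fixed by $\Mod(S)$. Since $\sigma(c)-1$ is invertible, each class in $H^1(S,\sigma)$ is represented by a unique cocycle $\xi$ with $\xi(c)=0$. If the class has finite orbit under the stabilizer of $\sigma$, then so does $\xi$. This stabilizer has finite index in $\Mod(S)$, so the representation
$$\gamma\longmapsto\begin{pmatrix}\sigma(\gamma)&\xi(\gamma)\\0&1\end{pmatrix}$$
has finite orbit. By Theorem \ref{main} its image is finite. A finite group of affine transformations has a fixed point, so $\xi$ is a coboundary.
\end{proof}

\section{Further observations}\label{further}

\subsection{Conjugacy classes}
Theorem \ref{main} also constrains finite orbits on character varieties, in ranks to which Theorem \ref{LL} does not apply.

\begin{corollary}
Let $\Sigma$ be a compact surface, cut by a simple closed curve into two subsurfaces $S$ and $S'$, where $S$ has genus at least $3$. Let $\rho$ be a complex representation of $\pi_1(\Sigma)$ whose conjugacy class has finite orbit under $\Mod(S)$. If $\rho|_{\pi_1(S')}$ is irreducible, then $\rho(\pi_1(S))$ is finite.
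\end{corollary}

\begin{proof}
Place the base point on the separating curve. Each element of a finite index subgroup of $\Mod(S)$ acts on $\rho$ as conjugation by a matrix. It acts trivially on $\pi_1(S')$, so this matrix is scalar by Schur's lemma. The homomorphism $\rho|_{\pi_1(S)}$ therefore has finite orbit, and Theorem \ref{main} applies.
\end{proof}

\subsection{Low genus}

\begin{example}\label{low}
In genus $0$ the mapping class group acts trivially on homology, so it fixes every character of $\pi_1(S,*)$. When $S$ has at least two boundary components, there are characters with infinite image.

In genus $1$ a counterexample comes from the quaternion origami (see \cite{HS}, \cite{MY}), and it can be checked by hand. For the one-holed torus, $\pi_1(S,*)$ is free on $a,b$, and $\Mod(S)$ is generated by the automorphisms $(a,b)\mapsto(a,ba)$ and $(a,b)\mapsto(ab^{-1},b)$. Both fix $[a,b]$. Consider pairs of affine transformations
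$$A(x)=\alpha x+u,\qquad B(x)=\beta x+v$$
of the lattice $\Z\oplus\Z i\oplus\Z j\oplus\Z k$ of quaternions, such that $\alpha$ and $\beta$ generate the quaternion group of order $8$ and $[A,B]=-\mathrm{id}$. The last condition reads $(1+\alpha)v+(1+\beta)u=0$, and so implies $|u|=|v|$. Each of the two generators of $\Mod(S)$ preserves these conditions and leaves one of $A$, $B$ unchanged. The common value $|u|=|v|$ is therefore invariant, and all orbits are finite. Now take $\alpha=i$, $\beta=j$, $u=1-j$ and $v=i-1$. The group generated by $A$ and $B$ contains $-\mathrm{id}$ and does not fix $0$. It has no fixed point in the real quaternions, so it is infinite.
\end{example}

We do not know whether Theorem \ref{main} holds in genus $2$. The proof of Proposition \ref{pic} breaks down there, since Lemma \ref{keel} is applied to a curve of genus $2$ attached to another curve of positive genus. We also do not know whether $\GL_r(\C)$ can be replaced in Theorem \ref{main} by an arbitrary group, as it can in Theorem \ref{BKMS}.

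\end{document}
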